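\documentclass[reqno,12pt]{article}

\usepackage{a4wide}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[utf8]{inputenc}

\numberwithin{equation}{section}

\newtheorem{theo}{Theorem}
\newtheorem{coro}{Corollary}
\newtheorem{prop}{Proposition}
\newtheorem{lem}{Lemma}
\theoremstyle{remark}
\newtheorem{Remark}{Remark}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Qbar}{\overline{\mathbb Q}}
\newcommand{\eps}{\varepsilon}
\newcommand{\ord}{\operatorname{ord}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\SL}{{\rm SL}_2(\Z)}
\newcommand{\calN}{\mathcal N}
\newcommand{\calQ}{\mathcal Q}
\newcommand{\calV}{\mathcal V}
\newcommand{\calF}{\mathcal F}
\newcommand{\calB}{\mathcal B}
\newcommand{\wt}{\widetilde}

\begin{document}

\title{Rational approximations to $e\pi$}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
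We prove that $e\pi$ and $\pi/e$ are not Liouville numbers. More generally, for every algebraic
number $\alpha$ we give an effective transcendence measure for $\pi e^\alpha$ which is polynomial
in the height. We also obtain an irrationality measure for $\log\pi$. The proof applies Siegel's
method to exponential polynomials whose coefficients are quasimodular forms, and $\pi$ enters
through the transformation $\tau\mapsto-1/\tau$. The zero estimate is a version of Shidlovskii's
lemma in two variables.
\end{abstract}

\section{Introduction}

The irrationality exponent $\mu(\xi)$ of an irrational real number $\xi$ is the infimum of the
$\kappa$ for which there exists $c>0$ such that
\begin{equation}\label{eqmesure}
\Big|\xi-\frac ab\Big|\geq\frac{c}{b^{\kappa}}\qquad\mbox{for all integers $a$ and $b\geq1$.}
\end{equation}
When there is no such $\kappa$, the number $\xi$ is called a Liouville number. The constants of
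classical analysis are expected to have exponent $2$, as algebraic irrationals do by Roth's
theorem. For most of them, however, no inequality of the form~\eqref{eqmesure} has been proved.

Two families are well understood. The first one is the ring $\mathbf E$ of values of Siegel's
$E$-functions \cite{siegel} at algebraic points, which contains $e^\alpha$ for all
$\alpha\in\Qbar$. Fischler and Rivoal proved that $\mathbf E$ contains no Liouville number
\cite{FRliouville}; see \cite{AF} for measures of algebraic independence. Following work of
Chudnovsky \cite{chud} and Zudilin \cite{zudilin}, they also obtained the exponent~$2$ for all
irrational values when the point and the Taylor coefficients are rational \cite{FR}. The second
family consists of logarithms of algebraic numbers. Mahler \cite{mahler} proved in 1953 that $\pi$
is not a Liouville number. The equality $\mu(\pi)=2$ was obtained recently \cite{openaipi}, and
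then extended to logarithms of rational numbers \cite{LJZ}.

These results do not apply to a number built from both families. The simplest such number is
$e\pi$, and even its irrationality was a well-known open problem until this month. A proof of
Schanuel's conjecture was announced by OpenAI on December~12, 2026 (see \cite[Remark~1]{lawton}).
It implies that $e\pi$ is transcendental, but Schanuel's conjecture is a qualitative statement and
does not give an inequality like~\eqref{eqmesure}. As far as we know, the following is the first
irrationality measure for $e\pi$ and for $\pi/e$.

\begin{theo}\label{th1}
For every $r\in\Q$ there is an effectively computable $c>0$ such that
$$
\Big|\pi e^r-\frac ab\Big|\geq\frac{c}{b^{\kappa}}\qquad\mbox{with }\kappa=10^{34},
$$
for all integers $a$ and $b\geq1$. In particular, $e\pi$ and $\pi/e$ are not Liouville numbers.
\end{theo}

Theorem~\ref{th1} is a special case of a bound in which both the exponent and the approximation
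are algebraic and may vary. We view $\Qbar$ as a subfield of $\C$, and $h$ denotes the absolute
logarithmic Weil height.

\begin{theo}\label{th2}
Let $d\geq1$ be an integer, $A\geq1$ and $0<\eps\leq1$. There is an effectively computable
$C=C(d,A,\eps)$ such that
\begin{equation}\label{eqth2}
\log|\pi e^\alpha-\beta|\geq-10^{34}\Big(\frac d\eps\Big)^8h(\beta)-C\,e^{\eps h(\alpha)}
\end{equation}
for all $\alpha,\beta\in\Qbar$ with $[\Q(\alpha,\beta):\Q]\leq d$ and $|\alpha|\leq A$.
\end{theo}

The linear dependence on $h(\beta)$ is best possible, by Dirichlet's theorem. When $\alpha$ is
fixed, we obtain a transcendence measure.

\begin{coro}\label{cor1}
Let $\alpha$ be an algebraic number of degree $d$, and let $n\geq1$. There is an effectively
computable $c>0$ such that
$$
|P(\pi e^\alpha)|\geq c\,H^{-10^{34}(dn)^8}
$$
for every non-zero $P\in\Z[X]$ of degree at most $n$ with coefficients at most $H$ in absolute
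value. In particular, $\pi e^\alpha$ is not a $U$-number in Mahler's classification.
\end{coro}

When $\beta$ is fixed, we obtain a weaker measure for the logarithms of $\pi/\beta$. It is
analogous to the measure proved in \cite{FRlog} for logarithms of values of $E$-functions, and we
state only two cases.

\begin{coro}\label{cor2}
Let $\xi$ be $\log\pi$ or $\log(2\pi)=-2\zeta'(0)$. For every $\eps>0$ there is an effectively
computable $C>0$ such that $|\xi-a/b|\geq\exp(-Cb^\eps)$ for all integers $a$ and $b\geq1$.
\end{coro}

Theorem~\ref{th2} implies that $\pi$ is not of the form $\beta e^\alpha$ with
$\alpha,\beta\in\Qbar$ and $\beta\neq0$; these numbers are conjectured to be exactly the units of
$\mathbf E$ (see \cite{FRfield}). It therefore gives a short proof of the transcendence of $e\pi$
and of $\log\pi$. We do not claim these qualitative statements as new, since they follow from
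Schanuel's conjecture. Our proof does not use the announced proof of that conjecture. We have not
examined it, and we do not know whether it can be made quantitative.

The expected exponent in Theorem~\ref{th1} is $2+\eps$. We have not tried to optimize the constant
$10^{34}$, and we see no way to reach $2+\eps$ by this method. Nor does the method apply to
$e+\pi$, or to the product of $\pi$ with an arbitrary element of $\mathbf E$ (see
Remark~\ref{remlimite}).

\bigskip

Let us describe the proof. Put $u=2\pi i\tau$ and $q=e^u$. Let $G$ be a quasimodular form with
integer coefficients, of weight $k+2l$ and depth at most $2l$. Then
$$
G(-1/\tau)=\tau^k\,(2\pi i)^{-2l}\,\wt G,\qquad\mbox{where }\wt G\in\Z[[q]][u].
$$
Thus $G$ has two expansions with integer coefficients, and the constant relating them is an $l$-th
power. We attach the factor $e^{lz}$ to the forms of weight $k+2l$, and use Siegel's lemma to
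construct a function
$$
\sum_{l}\sum_{j}G_{l,j}(\tau)\,\frac{z^j}{j!}\,e^{lz}
$$
of which many Taylor coefficients at $q=z=0$ vanish. Now take $z=\alpha$ and replace $\tau$ with
$-1/\tau$. The numbers $e^\alpha$ and $\pi$ then occur only through $\theta=e^\alpha/(2\pi i)^2$,
and the same is true for all derivatives in $z$. If $\theta$ is very close to an algebraic number,
we obtain series in $u$ and $q$ with algebraic coefficients which are very small on a disc of the
upper half-plane. A multiplicity estimate shows that one of them has moderate order at $q=0$. Its
leading coefficient is then too small for Liouville's inequality.

Several ideas come from earlier work. The treatment of the variable $z$ is that of Siegel
\cite{siegel}. Auxiliary functions built from $q$-expansions, whose integer coefficients grow only
polynomially, are used by Barr\'e-Sirieix, Diaz, Gramain and Philibert \cite{BDGP} and by
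Nesterenko \cite{nesterenko}. These authors evaluate them inside the unit disc, whereas we work at
another cusp. As in \cite{FR}, our multiplicity estimate combines a lemma of Shidlovskii's type
with a non-degeneracy statement. The first part is the modular Wronskian argument of Mason
\cite{mason} and Pellarin \cite{pellarin}. The use of very unequal degrees in the two variables
goes back to Dyson's lemma \cite{dyson}.

\bigskip

The paper is organized as follows. In \S\ref{secprereq} we collect the facts we need on
quasimodular forms and prove an analytic lemma. The multiplicity estimate is obtained in
\S\ref{seczeros}. Theorem~\ref{th2} and its consequences are proved in \S\ref{secpreuve}. The
non-degeneracy statement used in \S\ref{seczeros} is proved in \S\ref{secnondeg}.

\section{Prerequisites}\label{secprereq}

Throughout the paper, $\tau$ lies in the upper half-plane, $u=2\pi i\tau$ and $q=e^u$. We denote
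by $\calN$ the ring of finite sums
$$
F(\tau)=\sum_{n\geq0}u^nF_n(q)
$$
in which each $F_n$ is holomorphic in the unit disc. The $F_n$ are determined by $F$, because each
$q\neq0$ corresponds to infinitely many values of $u$. We let $\ord F$ be the least of the orders
of vanishing of the $F_n$ at $q=0$, with $\ord0=+\infty$. We write $\partial_u$ for the derivative
with respect to $u$ at fixed $q$. Neither $\partial_u$ nor $d/d\tau=2\pi i(\partial_u+q\partial_q)$
decreases the order.

For a polynomial $P$ with complex coefficients, in any number of variables, $\|P\|$ is the sum of
the absolute values of its coefficients.

\subsection{Quasimodular forms and their expansions at the cusp $0$}\label{subsecqm}

We refer to \cite{zagier} for the standard facts recalled here. The Eisenstein series
$$
E_2=1-24\sum_{t\geq1}\sigma_1(t)q^t,\quad
E_4=1+240\sum_{t\geq1}\sigma_3(t)q^t,\quad
E_6=1-504\sum_{t\geq1}\sigma_5(t)q^t
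$$
are algebraically independent over $\C$. If $\gamma\in\SL$ has second row $(\lambda,\lambda')$,
then $E_w(\gamma\tau)=(\lambda\tau+\lambda')^wE_w(\tau)$ for $w=4,6$, and
\begin{equation}\label{eqE2}
E_2(\gamma\tau)=(\lambda\tau+\lambda')^2
\Big(E_2(\tau)+\frac{12\lambda}{2\pi i(\lambda\tau+\lambda')}\Big).
\end{equation}
We write $(F|_k\gamma)(\tau)=(\lambda\tau+\lambda')^{-k}F(\gamma\tau)$.

A quasimodular form $G$ of weight $w$ is a linear combination of monomials
$E_2^{j_1}E_4^{j_2}E_6^{j_3}$ with $2j_1+4j_2+6j_3=w$. Its depth is its degree in $E_2$. We regard
$G$ as a polynomial in $E_2,E_4,E_6$; this defines $\|G\|$, and we call $G$ {\em integral} if this
polynomial has integer coefficients. The coefficient of $q^t$ in $G$ is denoted by $a_t(G)$.

\begin{lem}\label{lemmajorant}
If $G$ is a quasimodular form of weight $w$ and $0<y\leq1$, then
$$
\sum_{t\geq0}|a_t(G)|\,e^{-2\pi ty}\leq\|G\|\,(2/y)^w.
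$$
\end{lem}

\begin{proof}
The left-hand side is subadditive and submultiplicative in $G$, so it is enough to consider
$E_2$, $E_4$ and $E_6$. By the transformation formulas, the three sums are
\begin{align*}
2-E_2(iy)&=2+y^{-2}E_2(i/y)-6/(\pi y),\\
E_4(iy)&=y^{-4}E_4(i/y),\\
2-E_6(iy)&=2+y^{-6}E_6(i/y).
\end{align*}
We have $E_2(i/y)\leq1$, $E_6(i/y)\leq1$ and $E_4(i/y)\leq E_4(i)<2$. Hence each sum is at most
$3y^{-w}\leq(2/y)^w$.
\end{proof}

Fix an even integer $k\geq0$. For $l\geq0$, let $\calQ_l$ be the complex vector space of
quasimodular forms of weight $k+2l$ and depth at most $2l$. For $G\in\calQ_l$ we put
\begin{equation}\label{eqtilde}
\wt G=u^{2l}\,G\Big(E_2+\frac{12}u,E_4,E_6\Big)
=\sum_{j=0}^{2l}\frac{12^j}{j!}\,u^{2l-j}\,\frac{\partial^jG}{\partial E_2^j}.
\end{equation}
This is an element of $\calN$ of degree at most $2l$ in $u$, in which the coefficient of $u^{2l}$
is $G$. Let $a_{n,t}(\wt G)$ be the coefficient of $u^nq^t$ in $\wt G$. It is an integer if $G$ is
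integral. Lemma~\ref{lemmajorant} and the binomial formula give
\begin{equation}\label{eqmajtilde}
\sum_{n,t}|a_{n,t}(\wt G)|\,e^{-2\pi ty}\leq13^{2l}\,\|G\|\,(2/y)^{k+2l}
\qquad(0<y\leq1).
\end{equation}

\begin{lem}\label{lemtilde}
\begin{itemize}
\item[$(i)$] For $G\in\calQ_l$ we have $G(-1/\tau)=\tau^k(2\pi i)^{-2l}\,\wt G(\tau)$.
\item[$(ii)$] For $G\in\calQ_l$, the space spanned by the functions $\partial_u^j\wt G$,
$0\leq j\leq2l$, is stable under $F\mapsto F|_k\gamma$ for every $\gamma\in\SL$.
\item[$(iii)$] If a finite sum $\sum_l\sum_{j=0}^{2l}\partial_u^j\wt G_{l,j}$ with
$G_{l,j}\in\calQ_l$ is zero, then all the $G_{l,j}$ are zero.
\end{itemize}
\end{lem}

\begin{proof}
Let $\gamma$ have second row $(\lambda,\lambda')$ with $\lambda\neq0$, and put
$v=2\pi i\lambda'/\lambda$. Then $\lambda\tau+\lambda'=\lambda(u+v)/(2\pi i)$, so that
Eq.~\eqref{eqE2} gives
$$
G|_k\gamma=\Big(\frac{\lambda}{2\pi i}\Big)^{2l}(u+v)^{2l}\,
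G\Big(E_2+\frac{12}{u+v},E_4,E_6\Big)
=\Big(\frac{\lambda}{2\pi i}\Big)^{2l}\sum_{j=0}^{2l}\frac{v^j}{j!}\,\partial_u^j\wt G.
$$
The case $(\lambda,\lambda')=(1,0)$ is $(i)$. If $\lambda=0$, then
$G|_k\gamma=G=\partial_u^{2l}\wt G/(2l)!$. Since $v$ takes infinitely many values, the space in
$(ii)$ is equal to the span of all the $G|_k\gamma$, and this span is stable.

To prove $(iii)$, suppose that some $G_{l,j}$ is non-zero, and let $n$ be the largest value of
$2l-j$ among these terms. The coefficient of $u^n$ in the sum is
$\sum_{2l\geq n}\frac{(2l)!}{n!}G_{l,2l-n}$. Its terms have distinct weights and are not all zero,
so it does not vanish.
\end{proof}

\subsection{A consequence of the three circles theorem}\label{subsecanalytique}

The next lemma bounds the constant terms of an element of $\calN$ which is small on a disc. The
disc is allowed to be much smaller than the degree in $u$.

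\begin{lem}\label{lemanalytique}
Let $L$ be an integer, $2\leq Y\leq L$, $0<\eta\leq1$, $B>0$ and $D\geq0$. Let $\Delta$ be the
closed disc with diameter $[i(\eta+Y/2),\,i(\eta+2Y)]$. Assume that
$F=\sum_{n=0}^{2L-1}u^nF_n(q)\in\calN$ satisfies
$$
\sum_n|F_n(q)|\leq B\ \mbox{ for }\im\tau\geq\eta,
\qquad
|F(\tau)|\leq Be^{-D}\ \mbox{ for }\tau\in\Delta.
$$
Then $|F_n(0)|\leq c_L\,B\,e^{-DY/(3L)}$ for every $n$, where $c_L$ is effectively computable and
depends only on $L$.
\end{lem}

\begin{proof}
The map
$$
\tau\longmapsto\zeta=\frac{\tau-i\eta-iY}{\tau-i\eta+iY}
$$
sends the half-plane $\im\tau>\eta$ onto the unit disc, and $\Delta$ onto the disc
$|\zeta|\leq1/3$. Let $f=F(\tau)/(2\pi(\tau+i))^{2L}$. Since $2\pi|\tau+i|\geq\max(1,|u|)$, we have
$|f|\leq B$ for $|\zeta|<1$ and $|f|\leq Be^{-D}$ for $|\zeta|\leq1/3$. Hadamard's three circles
theorem yields
$$
|f|\leq B\exp\Big(-D\min\Big(1,\frac{\log(1/|\zeta|)}{\log3}\Big)\Big).
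$$
On the segment $\Sigma$ of points $\tau=x+i(\eta+L)$ with $-L\leq x\leq L$, we have
$$
\frac1{|\zeta|^2}=1+\frac{4LY}{x^2+(L-Y)^2}\geq1+\frac{2Y}L.
$$
As $\log(1+x)\geq x/2$ on $[0,2]$, this gives $\log(1/|\zeta|)\geq Y/(2L)$. Since $2\log3<3$, we
obtain $|F|\leq c'_L\,Be^{-DY/(3L)}$ on $\Sigma$, with $c'_L=(4\pi(L+1))^{2L}$.

Now let $\tau=x+i(\eta+L)$ with $0\leq x\leq1$. The $2L$ points $\tau+j$, $-L\leq j<L$, lie on
$\Sigma$ and give the same value of $q$. The polynomial $\sum_nF_n(q)X^n$ has degree less than
$2L$, and its values at the points $X=u+2\pi ij$ are the numbers $F(\tau+j)$. These points are at
least $2\pi$ apart and are bounded in terms of $L$. Lagrange interpolation therefore gives
$|F_n(q)|\leq c_L\,Be^{-DY/(3L)}$. When $x$ varies in $[0,1]$, the point $q$ describes a circle
centred at $0$, and the maximum principle completes the proof.
\end{proof}

\section{A version of Shidlovskii's lemma}\label{seczeros}

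\subsection{Setting and known results}

Shidlovskii's lemma bounds the order of vanishing of remainders by means of a Wronskian. For
modular forms, the bound on the degree of the Wronskian is replaced with the valence formula. This
argument is known (see \cite{mason} and \cite[\S2]{pellarin}), and we include a proof of the form
we need.

\begin{prop}\label{propwronskien}
Let $k\geq0$ be even. Let $\calV\subset\calN$ be a complex vector space of finite dimension
$R\geq1$, stable under $F\mapsto F|_k\gamma$ for every $\gamma\in\SL$. If $\calF$ is a subspace of
$\calV$ such that $\ord F\geq\nu$ for all $F\in\calF$, then
$$
\nu\dim\calF\leq\frac{R(k+R-1)}{12}.
$$
\end{prop}

\begin{proof}
Choose a basis $(f_1,\ldots,f_R)$ of $\calV$ which contains a basis of $\calF$. Let $W$ be its
Wronskian with respect to $\tau$. It is a non-zero element of $\calN$, and
$\ord W\geq\sum_j\ord f_j\geq\nu\dim\calF$.

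Put $w=R(k+R-1)$. Multiplying all the $f_j$ by a function $g$ multiplies the Wronskian by $g^R$.
Composing them with $\gamma$ replaces it with $(d\gamma/d\tau)^{R(R-1)/2}\,W\circ\gamma$. Hence the
Wronskian of the $f_j|_k\gamma$ is $W|_w\gamma$. It follows that $W|_w\gamma=\chi(\gamma)W$, where
$\chi(\gamma)$ is the determinant of $\gamma$ acting on $\calV$.

The translation $\tau\mapsto\tau+1$ acts unipotently on $\calV$, because $F(\tau+1)-F(\tau)$ has
smaller degree in $u$ than $F$. The conjugates of this translation generate $\SL$, so $\chi=1$. In
particular $W$ is periodic, and thus does not involve $u$. It is therefore a non-zero holomorphic
modular form of weight $w$, and the valence formula gives $\ord W\leq w/12$.
\end{proof}

\subsection{A multiplicity estimate in two variables}\label{subsecmult}

Let $k\geq0$ be even, and let $K,L,\rho$ be positive integers with $\rho\leq L$. Consider forms
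$G_{l,j}\in\calQ_l$, for $0\leq l<L$ and $0\leq j<K$, which are not all zero. Given $\alpha\in\C$
and $\beta\in\C\setminus\{0\}$, we define for $s\geq0$
\begin{equation}\label{eqdefPsi}
P_l(z)=\sum_{j=0}^{K-1}G_{l,j}\frac{z^j}{j!},\qquad
H_{l,s}=\Big(\Big(\frac d{dz}+l\Big)^sP_l\Big)(\alpha)\in\calQ_l,\qquad
\Psi_s=\sum_{l=0}^{L-1}\beta^l\,\wt H_{l,s}.
\end{equation}

\begin{theo}\label{thmult}
There exists $s$ such that $0\leq s<\rho K$ and
$$
\ord\Psi_s\leq\frac{L}{12\rho}\,(k+KL^2).
$$
\end{theo}

When $k$ is large compared with $KL^2$, this bound is sharp up to an absolute factor. Indeed the
$G_{l,j}$ depend on about $KL^2k/12$ parameters, and the inequalities $\ord\Psi_s\geq\nu$ for all
$s<\rho K$ amount to at most $2\rho KL\nu$ linear conditions.

To prove Theorem~\ref{thmult}, let $\calB_l\subset\calQ_l$ be the span of
$G_{l,0},\ldots,G_{l,K-1}$. Let $\calV$ be the span of the functions $\partial_u^j\wt G$ with
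$0\leq l<L$, $G\in\calB_l$ and $j\geq0$. Let $\calF\subset\calV$ be the span of the functions
$\partial_u^j\Psi_s$ with $0\leq s<\rho K$ and $j\geq0$. Proposition~\ref{propwronskien} is useful
only if $\calF$ is not too small. This is the purpose of the following statement, proved in
\S\ref{secnondeg}.

\begin{prop}\label{propnondeg}
We have $\dim\calF\geq\frac\rho L\dim\calV$.
\end{prop}

\begin{proof}[Proof of Theorem~\ref{thmult}]
By Lemma~\ref{lemtilde}, the space $\calV$ is stable under $\SL$ in weight $k$ and has dimension
\begin{equation}\label{eqdimV}
R=\sum_{l=0}^{L-1}(2l+1)\dim\calB_l,\qquad\mbox{so that }1\leq R\leq KL^2.
\end{equation}
Let $\nu$ be the least of the orders of the $\Psi_s$ for $s<\rho K$. It is finite, because
$\calF\neq\{0\}$ by Proposition~\ref{propnondeg}. Every element of $\calF$ has order at least
$\nu$. Propositions~\ref{propwronskien} and~\ref{propnondeg} give $\nu\rho R/L\leq R(k+R-1)/12$,
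and the result follows.
\end{proof}

\section{Proof of the main result}\label{secpreuve}

We state in \S\ref{subsecparam} the bound that the method gives directly. The auxiliary function is
constructed in \S\ref{subsecconstr}, and the bound is proved in \S\ref{subsecfin}. The results of
the introduction are deduced in \S\ref{subsecdeduction}.

\subsection{Setting, notation and parameters}\label{subsecparam}

Let $d$, $A$ and $\eps$ be as in Theorem~\ref{th2}. We put
$$
\delta=d/\eps,\qquad m=\big\lceil5\cdot10^4\,\delta^{8/7}\big\rceil.
$$
Then
\begin{equation}\label{eqm}
m>3840\,\delta\log m\qquad\mbox{and}\qquad4m^7\leq10^{34}\delta^8.
\end{equation}
The second inequality is immediate. For the first one, write $x=\delta^{1/7}\geq1$. We have
$\log(5\cdot10^4x^8)\leq11+8(x-1)\leq11x$. As $y/\log y$ increases for $y\geq e$, we obtain
$m/\log m\geq5\cdot10^4\,\delta/11$.

\begin{prop}\label{propprincipale}
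There is an effectively computable integer $K_0\geq10$, depending only on $m$ and $A$, with the
following property. Let $K\geq K_0$ be an integer. Let $\alpha$ and $\beta\neq0$ be algebraic
numbers such that
\begin{equation}\label{eqhyp}
[\Q(\alpha,\beta):\Q]\leq d,\quad|\alpha|\leq A,\quad
h(\alpha)\leq\frac2\eps\log K,\quad m^4h(\beta)\leq K\log K.
\end{equation}
Then
$$
\Big|\frac{e^\alpha}{(2\pi i)^2}-\beta\Big|>\exp(-m^3K\log K).
$$
\end{prop}

Let $K$, $\alpha$ and $\beta$ be as in this statement. Let $k$ be the multiple of $64$ such that
$K\log K-64<k\leq K\log K$. The other parameters are
\begin{equation}\label{eqparam}
L=m^4,\qquad\rho=m^3,\qquad S=\rho K,\qquad T=\frac{m^5k}{64},\qquad
Y=\frac{m^2}{16},\qquad\eta=\frac1m.
\end{equation}
The disc $\Delta$ is that of Lemma~\ref{lemanalytique}. We put $\theta=e^\alpha/(2\pi i)^2$ and
assume that the conclusion of Proposition~\ref{propprincipale} fails. Then
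\begin{equation}\label{eqabsurde}
|\theta-\beta|\leq e^{-m^3k}.
\end{equation}
In particular $|\theta|\leq e^A$ and $|\beta|\leq e^A$.

We write $X\preceq X'$ when $X\leq C_1^KX'$ for some effectively computable $C_1$ depending only on
$m$ and $A$. Since $k/K$ tends to infinity with $K$, the relation $X\preceq X'$ implies
$X\leq2^kX'$ once $K_0$ is large enough. For instance,
\begin{equation}\label{eqfact}
L^S\preceq1,\qquad K!\preceq e^k,\qquad S!\geq(S/e)^S\geq K^S\geq e^{m^3k}.
\end{equation}
We also take $K_0$ so large that $KL^2\leq k/5$.

\subsection{Construction and properties of the approximants}\label{subsecconstr}

We use Siegel's lemma in the following form \cite[Lemma~2.9.1]{BG}. Consider a homogeneous linear
system in $N$ unknowns with at most $N/2$ equations, whose coefficients are integers of absolute
value at most $M\geq1$. Then it has a non-zero solution in integers of absolute value at most $NM$.

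\begin{lem}\label{lemsiegel}
There exist integral forms $G_{l,j}\in\calQ_l$, for $0\leq l<L$ and $0\leq j<K$, not all zero, such
that
$$
\sum_{l,j}\|G_{l,j}\|\preceq(3m^5)^k
$$
and such that for every $t<T$ the function
$$
\varphi_t(z)=\sum_{l,j}a_t(G_{l,j})\,\frac{z^j}{j!}\,e^{lz}
$$
vanishes to order at least $2S$ at $z=0$.
\end{lem}

\begin{proof}
The unknowns are the coefficients of the $G_{l,j}$ as polynomials in $E_2,E_4,E_6$. For even
$w\geq0$, the number of monomials of weight $w$ in $E_4$ and $E_6$ is $\lfloor w/12\rfloor$ or
$\lfloor w/12\rfloor+1$. Hence
$$
\dim\calQ_l\geq(2l+1)\Big(\frac{k-2L}{12}-1\Big)\geq(2l+1)\frac k{16}.
$$
The number $N$ of unknowns thus satisfies $N\geq KL^2k/16=4ST$, and also $N\preceq1$. The $2ST$
equations are
\begin{equation}\label{eqtaylor}
\varphi_t^{(s)}(0)=\sum_l\sum_{j\leq s}\binom sj\,l^{s-j}\,a_t(G_{l,j})=0
\qquad(0\leq t<T,\ 0\leq s<2S).
\end{equation}
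Here $\binom sjl^{s-j}\leq(l+1)^s\leq L^{2S}\preceq1$. If $G$ is a monomial of $\calQ_l$ and $t<T$,
then Lemma~\ref{lemmajorant} with $y=m^{-5}$ gives
$$
|a_t(G)|\leq e^{\pi k/32}(2m^5)^{k+2L}\preceq(3m^5)^k.
$$
It remains to apply Siegel's lemma.
\end{proof}

We now define $P_l$, $H_{l,s}$ and $\Psi_s$ by Eq.~\eqref{eqdefPsi}, using these forms. The
estimates below are uniform in $s<S$. We begin with the coefficients of $\Psi_s$.

\begin{lem}\label{lemcoeff}
Let $0\leq s<S$. There exist polynomials $R_{n,t}\in\Q[X_1,X_2]$, for $0\leq n<2L$ and $t\geq0$,
such that
$$
\sum_lx^l\,\wt H_{l,s}=\sum_{n,t}R_{n,t}(\alpha,x)\,u^nq^t\qquad\mbox{for every }x\in\C.
$$
They have degree less than $K$ in $X_1$ and less than $L$ in $X_2$, the polynomials $K!\,R_{n,t}$
have integer coefficients, and
\begin{equation}\label{eqmajR}
\sum_{n,t}\|R_{n,t}\|\,e^{-2\pi t/m}\preceq(6m^6)^k.
\end{equation}
\end{lem}

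\begin{proof}
Let $U_{l,j}(X)=(d/dX+l)^s(X^j/j!)$. Then $K!\,U_{l,j}\in\Z[X]$ and
$\|U_{l,j}\|\leq(l+1)^s\preceq1$. Since $H_{l,s}=\sum_jU_{l,j}(\alpha)G_{l,j}$, we may take
$$
R_{n,t}=\sum_{l,j}a_{n,t}(\wt G_{l,j})\,U_{l,j}(X_1)\,X_2^l.
$$
The bound~\eqref{eqmajR} follows from Lemma~\ref{lemsiegel} and from Eq.~\eqref{eqmajtilde} with
$y=1/m$.
\end{proof}

The bounds on the degrees of $R_{n,t}$ and on $|\alpha|$, $|\beta|$, $|\theta|$ imply
\begin{equation}\label{eqvaleursR}
|R_{n,t}(\alpha,\beta)|\preceq\|R_{n,t}\|,\qquad
|R_{n,t}(\alpha,\beta)-R_{n,t}(\alpha,\theta)|\preceq|\beta-\theta|\,\|R_{n,t}\|,
\end{equation}
uniformly in $n$ and $t$.

\begin{lem}\label{lempetit}
For $0\leq s<S$ and $\tau\in\Delta$ we have $|\Psi_s(\tau)|\preceq(3m^7)^k\,e^{-m^3k/4}$.
\end{lem}

\begin{proof}
Put $A_t=\sum_{l,j}|a_t(G_{l,j})|$. The formula for the derivatives in Eq.~\eqref{eqtaylor} shows
that $|\varphi_t^{(n)}(0)|\leq A_tL^n$ for all $n,t\geq0$. By Taylor's formula,
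$|\varphi_t^{(s)}(\alpha)|\leq A_tL^se^{LA}\preceq A_t$ for every $t$. If $t<T$, then
$\varphi_t^{(s)}$ vanishes at $0$ to order at least $S$, and Eq.~\eqref{eqfact} gives
$$
|\varphi_t^{(s)}(\alpha)|\leq A_tL^s\sum_{n\geq S}\frac{(LA)^n}{n!}
\leq A_tL^s\,\frac{(LA)^S}{S!}\,e^{LA}\preceq A_t\,e^{-m^3k}.
$$
Consider the function
$$
\Phi_s=\sum_le^{l\alpha}H_{l,s}=\sum_{t\geq0}\varphi_t^{(s)}(\alpha)\,q^t,
$$
and let $y=1/(6Y)=8/(3m^2)$. We have $2\pi Ty=\pi m^3k/12\geq m^3k/4$. Treating the cases $t<T$
and $t\geq T$ separately, we obtain
$|\varphi_t^{(s)}(\alpha)|\,e^{-2\pi ty}\preceq A_t\,e^{-m^3k/4}$ for every $t$. Therefore, if
$\im\tau'\geq2y$, Lemmas~\ref{lemmajorant} and~\ref{lemsiegel} give
\begin{equation}\label{eqPhi}
|\Phi_s(\tau')|\preceq e^{-m^3k/4}\sum_{t\geq0}A_t\,e^{-2\pi ty}
\preceq e^{-m^3k/4}\,(6m^5/y)^k\leq e^{-m^3k/4}\,(3m^7)^k.
\end{equation}

Now let $\tau\in\Delta$. Then $|\tau|\geq1$. Moreover $\Delta$ is contained in the disc with
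diameter $[0,3iY]$, so that $\im(-1/\tau)\geq1/(3Y)=2y$. By Lemma~\ref{lemtilde}~$(i)$,
$$
\sum_l\theta^l\,\wt H_{l,s}(\tau)=\tau^{-k}\,\Phi_s(-1/\tau),
$$
and the left-hand side thus satisfies the bound~\eqref{eqPhi}. Finally, on $\Delta$ we have
$|q|\leq e^{-2\pi/m}$, and $|u|$ is bounded in terms of $m$. Eqs.~\eqref{eqabsurde},
\eqref{eqmajR} and~\eqref{eqvaleursR} yield
$$
\Big|\Psi_s(\tau)-\sum_l\theta^l\,\wt H_{l,s}(\tau)\Big|\preceq(6m^6)^k\,e^{-m^3k},
$$
which proves the lemma.
\end{proof}

\subsection{Proof of Proposition~\ref{propprincipale}}\label{subsecfin}

Theorem~\ref{thmult} provides $s<S$ such that the order $\nu$ of $\Psi_s$ satisfies
\begin{equation}\label{eqnu}
\nu\leq\frac m{12}(k+KL^2)\leq\frac{mk}{10}.
\end{equation}
In particular $e^{2\pi\nu/m}\leq e^{\pi k/5}\leq2^k$. We fix this $s$ and put
$$
F=q^{-\nu}\Psi_s=\sum_{n=0}^{2L-1}u^nF_n(q),\qquad
F_n(q)=\sum_{t\geq\nu}R_{n,t}(\alpha,\beta)\,q^{t-\nu}.
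$$
By definition of $\nu$, we can choose $n_0$ such that the algebraic number
$$
\Lambda=K!\,F_{n_0}(0)=K!\,R_{n_0,\nu}(\alpha,\beta)
$$
is non-zero. We shall bound $|\Lambda|$ from above and from below.

\medskip

For $\im\tau\geq\eta=1/m$, Eqs.~\eqref{eqmajR} and~\eqref{eqvaleursR} give
$$
\sum_n|F_n(q)|\preceq e^{2\pi\nu/m}(6m^6)^k\leq(12m^6)^k.
$$
On $\Delta$ we have $\im\tau\leq3Y$, so that Eq.~\eqref{eqnu} gives
$|q|^{-\nu}\leq e^{3\pi m^3k/80}\leq e^{m^3k/8}$. Hence, by Lemma~\ref{lempetit},
$$
|F(\tau)|\preceq(3m^7)^k\,e^{-m^3k/8}\qquad\mbox{for }\tau\in\Delta.
$$
If $K_0$ is large enough, Lemma~\ref{lemanalytique} therefore applies with $B=m^{8k}$ and
$D=m^3k/8$. With these values $DY/(3L)=mk/384$. Using $K!\preceq e^k$, we obtain
\begin{equation}\label{eqhaut}
\log|\Lambda|\leq9k\log m-\frac{mk}{384}.
\end{equation}

\medskip

For the lower bound we use Liouville's inequality \cite[Proposition~3.14]{waldschmidt}. Let
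$Q\in\Z[X_1,X_2]$ have degree at most $N_1$ in $X_1$ and at most $N_2$ in $X_2$. If
$Q(\alpha,\beta)\neq0$, then
$$
\log|Q(\alpha,\beta)|\geq-(d-1)\log\|Q\|-d\,\big(N_1h(\alpha)+N_2h(\beta)\big).
$$
We take $Q=K!\,R_{n_0,\nu}$. By Eq.~\eqref{eqmajR} we have $\|Q\|\preceq e^k(12m^6)^k$, so that
$\|Q\|\leq m^{7k}$. By Eq.~\eqref{eqhyp},
$$
d\,\big(Kh(\alpha)+Lh(\beta)\big)\leq3\delta K\log K\leq4\delta k.
$$
Consequently
\begin{equation}\label{eqbas}
\log|\Lambda|\geq-7(d-1)k\log m-4\delta k.
\end{equation}
Comparing Eqs.~\eqref{eqhaut} and~\eqref{eqbas}, we find
$$
\frac m{384}\leq(7d+2)\log m+4\delta\leq10\,\delta\log m.
$$
This contradicts Eq.~\eqref{eqm}. Only finitely many conditions have been imposed on $K_0$; they
are effective and involve only $m$ and $A$. Proposition~\ref{propprincipale} is proved. \qed

\begin{Remark}\label{remlimite}
It is essential that $d/dz$ maps $e^{lz}$ to a rational multiple of itself. This is why all the
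$\Phi_s$ lead to the same number $\theta$. If $e^{z}$ were replaced with a general $E$-function
$f$, the derivatives of $f^l$ would bring in $f'(\alpha)/f(\alpha)$, and $\Lambda$ would no longer
be algebraic.
\end{Remark}

\subsection{Proof of Theorem~\ref{th2} and of its consequences}\label{subsecdeduction}

\begin{proof}[Proof of Theorem~\ref{th2}]
We may assume that $|\pi e^\alpha-\beta|\leq e^{-A}$, since otherwise Eq.~\eqref{eqth2} holds with
any $C\geq A$. Then $|\beta|\geq e^{-A}$. We put $\alpha'=-2\alpha$ and $\beta'=-1/(4\beta^2)$, so
that
$$
\Big|\frac{e^{\alpha'}}{(2\pi i)^2}-\beta'\Big|
=\frac14\,\Big|\frac1{\beta^2}-\frac1{(\pi e^\alpha)^2}\Big|
\leq e^{3A}\,|\pi e^\alpha-\beta|.
$$
We have $h(\alpha')\leq h(\alpha)+\log2$ and $h(\beta')\leq2h(\beta)+\log4$.

We apply Proposition~\ref{propprincipale} to $\alpha'$ and $\beta'$, with $2A$ in place of $A$.
For $K$ we take the least integer $K\geq K_0$ such that $K^2\geq e^{\eps h(\alpha')}$ and
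$K\log K\geq m^4h(\beta')$. As $K\geq10$, we have $K\log K\leq2(K-1)\log(K-1)\leq2(K-1)^2$. The
minimality of $K$ then implies
$$
K\log K\leq K_0^2+2e^{\eps h(\alpha')}+2m^4h(\beta').
$$
It follows that
$$
\log|\pi e^\alpha-\beta|\geq
-4m^7h(\beta)-4m^3e^{\eps h(\alpha)}-m^3K_0^2-2m^7\log4-3A,
$$
and we conclude by the second inequality in Eq.~\eqref{eqm}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th1}]
We may assume that $|\pi e^r-a/b|\leq1$. Then $h(a/b)\leq\log b+\log(\pi e^r+1)$, and we apply
Theorem~\ref{th2} with $d=\eps=1$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor1}]
Let $\beta_1,\ldots,\beta_{n'}$ be the roots of $P$, counted with multiplicities. Then
$|P(\pi e^\alpha)|\geq\prod_j|\pi e^\alpha-\beta_j|$. The sum $\sum_jh(\beta_j)$ is at most the
logarithm of the Mahler measure of $P$, hence at most $\log((n+1)H)$. It suffices to apply
Theorem~\ref{th2} to each factor, with $\eps=1$ and with $dn$ in place of $d$.
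\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor2}]
We may assume that $\eps\leq1$ and $|\xi-a/b|\leq1$, so that $|a|\leq3b$. Let
$\beta=\pi e^{-\xi}$, which is $1$ or $1/2$. Then
$|\pi e^{-a/b}-\beta|=\beta\,|e^{\xi-a/b}-1|\leq2\,|\xi-a/b|$. We apply Theorem~\ref{th2} with
$\alpha=-a/b$, $d=1$ and $A=3$, noting that $e^{h(\alpha)}\leq3b$.
\end{proof}

\section{Proof of non-degeneracy}\label{secnondeg}

In this section we prove Proposition~\ref{propnondeg}. The notation is that of
\S\ref{subsecmult}, and no arithmetic assumption is made. The main point is that $\rho K$
derivatives in $z$ are enough to separate any $\rho$ of the $L$ weights.

\begin{lem}\label{lemseparation}
Let $I\subset\{0,\ldots,L-1\}$ have $\rho$ elements. Then the vectors $(\beta^lH_{l,s})_{l\in I}$,
for $0\leq s<\rho K$, span $\bigoplus_{l\in I}\calB_l$.
\end{lem}

\begin{proof}
For each $l\in I$ let $\psi_l$ be a linear form on $\calB_l$, and assume that
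$\sum_{l\in I}\psi_l(\beta^lH_{l,s})=0$ for all $s<\rho K$. We must show that all the $\psi_l$
vanish. Put
$$
g(z)=\sum_{l\in I}\beta^l\,e^{l(z-\alpha)}\sum_{j=0}^{K-1}\psi_l(G_{l,j})\frac{z^j}{j!}.
$$
By Eq.~\eqref{eqdefPsi}, the assumption means that $g^{(s)}(\alpha)=0$ for all $s<\rho K$. The
function $g$ is annihilated by the operator $\prod_{l\in I}(d/dz-l)^K$, which has constant
coefficients and order $\rho K$. Hence $g=0$. The functions $z^je^{lz}$ are linearly independent
and $\beta\neq0$, so $\psi_l(G_{l,j})=0$ for all $l\in I$ and all $j$. Since the $G_{l,j}$ span
$\calB_l$, we obtain $\psi_l=0$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{propnondeg}]
By Lemma~\ref{lemtilde}~$(iii)$, the maps $G\mapsto\partial_u^j\wt G$ give an isomorphism
$$
\bigoplus_{j\geq0}\ \bigoplus_{\substack{0\leq l<L\\2l\geq j}}\calB_l\ \simeq\ \calV.
$$
We have $\partial_u^j\wt H_{l,s}=0$ when $2l<j$. Therefore $\partial_u^j\Psi_s$ lies in the
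summand of index $j$, where its components are the $\beta^lH_{l,s}$ with $2l\geq j$.

Let $I$ consist of $\rho$ indices $l$ for which $(2l+1)\dim\calB_l$ is largest. Consider the
projection of $\calV$ that keeps only the components with $l\in I$. Lemma~\ref{lemseparation},
applied for each $j$, shows that the restriction of this projection to $\calF$ is surjective. Each
$\calB_l$ with $l\in I$ occurs $2l+1$ times in the image. Using Eq.~\eqref{eqdimV}, we conclude
that
\[
\dim\calF\geq\sum_{l\in I}(2l+1)\dim\calB_l
\geq\frac\rho L\sum_{l=0}^{L-1}(2l+1)\dim\calB_l=\frac\rho L\dim\calV.\qedhere
\]
\end{proof}

\bigskip

\noindent Keywords: irrationality measures, transcendence measures, $E$-functions, quasimodular
forms, multiplicity estimates.

\medskip

\noindent MSC 2020: 11J82 (Primary), 11J91, 11F11 (Secondary).

\end{document}
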